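# Gates, transition forms and Mather's escape conjecture in quasi-periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mather conjectured that a generic time-periodic convex Lagrangian system with at least two degrees of freedom has a trajectory whose speed tends to infinity. We prove this for every Tonelli Lagrangian on $\mathbb T^n$, $n\ge2$, in every $C^r$ topology with $2\le r\le\infty$, provided that the perturbing potential is allowed one additional, generic, spatial frequency. No integrability, hyperbolicity or smallness is assumed. The proof has four stages: (i) a slow modulation opens a gap in the Aubry sets along a resonance; (ii) the cohomology class is changed while an orbit crosses the gap; (iii) these changes are shadowed by true orbits; (iv) the construction is repeated on longer and longer scales. For periodic potentials, the same tools give generic diffusion for an arbitrary Tonelli system coupled to a heavy rotator.

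## 1. Introduction

Take a convex Lagrangian system on $\mathbb T^n$ that depends periodically on time. If $n=1$, KAM curves may bound the speed of every trajectory, and they survive small perturbations. If $n\ge2$, KAM tori do not separate the phase space. Mather conjectured that a generic system then has a trajectory whose speed tends to infinity (see [16], and [10] for a recent discussion). This is the global, non-perturbative form of the problem of Arnold diffusion.

The usual approach starts from a normally hyperbolic invariant manifold with a homoclinic channel, and shadows the resulting pseudo-orbits, as in Delshams, Gidea and Roldán [8]. Such manifolds are available for suitable geodesic flows at high energy [5, 9], for a priori unstable systems [7], and near integrable systems [11, 12]. For an arbitrary Lagrangian none is known to exist. Generic hyperbolicity of Aubry sets is studied in [20] in the $C^2$ topology. To my knowledge, the conjecture is open on tori in the smooth topologies.

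Our main result, Theorem 6.1, concerns the Lagrangians
$$L(q,\dot q,t)+V(q,t,y+\varpi q_n),$$
where $L$ is any Tonelli Lagrangian on $\mathbb T^n$, $n\geq 2$, and $V$ is periodic in all its arguments. **For a residual set of pairs $(\varpi,V)\in\mathbb R\times C^r$ there are a phase $y$ and a trajectory with $|\dot q(t)|\to\infty$.** The set is residual in the whole space, so there is no cusp condition. The extra frequency is essential to the proof. Nothing is claimed for a prescribed $\varpi$, and the case $\varpi=0$, which is the conjecture as originally posed, is not settled here.

The first ingredient is a *gate*: a region that the Aubry set avoids, and that every curve winding in a given direction must cross. Gates correspond to flat pieces of Mather's $\alpha$-function and persist under $C^0$-small changes of the potential. They take the place of the normally hyperbolic manifold. They are treated in Section 3, after some background in Section 2. Their persistence is a quantitative form of the semicontinuity of Aubry sets in [3].

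The second ingredient, in Section 4, is a *transition form*, which takes the place of the transition map of [8]. It interpolates between two cohomology classes across a gate, and it is closed outside a thin tube. We show that minimizers can be kept out of such a tube with high probability. Cheng and Yan [7] obtained the corresponding genericity from the Hölder regularity of barrier functions on an invariant cylinder. We use a finite chain of classes and a convexity argument in the spirit of the isolation lemma of [17].

The third ingredient is a variational shadowing lemma, proved in Section 5. It descends from the constructions of Mather [16] and Bernard [2].

The fourth ingredient is slow modulation, in Section 6. When $\varpi$ is close to a rational number, the medium is a slowly modulated periodic one. This creates gates whatever the underlying dynamics is, in the way that flat pieces arise in one-dimensional homogenization [13]. We then pass from one rational approximation to the next, as in [1], while continuing the same variational problem. The Appendix treats a periodic model in which the slow variable is a heavy particle.

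In summary, an escaping orbit is produced by repeating the following operations:

- Move $\varpi$ slightly off a rational number, so as to open gates along a long segment of cohomology classes.
- Perturb the potential inside the gates, so that nearby classes can be joined.
- Attach the variational problem of the previous stage to the new Aubry set.
- Extend this problem along the segment.

## 2. Preliminaries

### 2.1. Aubry sets

Let $M$ be a closed connected Riemannian manifold, $\mathbb T=\mathbb R/\mathbb Z$ and $X=M\times\mathbb T$. A *Tonelli Lagrangian* is a $C^2$ function $L$ on $TM\times\mathbb T$ that is superlinear in $v$ and satisfies
$$\partial_v^2L>0,\qquad |\partial_tL|\le C(1+|v\cdot\partial_vL-L|).$$
The last condition is a standard form of completeness. It is inherited by $L+V$ when $V$ is bounded in $C^1$, also on covering spaces. By Gronwall's inequality, the speed of a solution at time $t$ bounds its speed on $[t-1,t+1]$. Tonelli's compactness theorem applies, and local minimizers for the uniform topology are solutions [15].

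A *curve* is an absolutely continuous map $\gamma:[a,b]\to M$, regarded as the curve $(\gamma(t),t)$ in $X$. A *loop* is a curve that is closed in $X$, so its duration is a positive integer. We concatenate curves after integer shifts of time. Any two points of $X$ are joined by a curve of duration at most $2$ and bounded speed.

Fix smooth maps $\theta_1,\dots,\theta_b:M\to\mathbb T$ representing a basis of $H^1(M;\mathbb Z)$, taken linear when $M$ is a torus. Put $\theta_0=t$ and $\eta_c=\sum_{i\ge1}c_i\,d\theta_i$ for $c\in\mathbb R^b$. For $V\in C^2(X)$ set
$$\omega_c=\eta_c-\alpha(c)\,dt,\qquad A_c(\gamma)=\int(L+V)\,dt-\int_\gamma\omega_c,$$
where $\alpha(c)=\alpha(c,V)$ is the least number for which $A_c\ge0$ on all loops.

The Aubry set $\mathcal A(c)\subset X$ consists of the points lying on loops of arbitrarily small action. Two of its points are in the same *static class* if there are such loops through both. We use the following facts; see [2, 15, 16].

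**(A1)** The function $\alpha$ is convex in $(c,V)$, superlinear in $c$, and $1$-Lipschitz in $V$ for the uniform norm. The set $\mathcal A(c)$ is nonempty and compact. Each static class is compact, and carries a probability measure $\mu$ such that $-\mu$ is a subgradient of $V\mapsto\alpha(c,V)$.

**(A2)** (Massart [14].) There is $u\in C^1(X)$ such that $e=L+V-\omega_c-du$ is nonnegative, and is positive over $X\setminus\mathcal A(c)$. Its zero set is the compact invariant Aubry set $\tilde{\mathcal A}(c)\subset TM\times\mathbb T$.

Since $A_c(\gamma)$ equals $\int e\,dt$ plus the increment of $u$, (A2) has three consequences. Orbits in $\tilde{\mathcal A}(c)$ minimize $A_c$ among all curves with the same endpoints in $X$. Long minimizers with fixed endpoints have action bounded independently of their duration. Sufficiently long curves of bounded action enter any given neighborhood of $\tilde{\mathcal A}(c)$.

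**(A3)** Given a static class and $\varepsilon>0$, any two points of a small enough neighborhood of the class are joined by a curve with $\int e\,dt\le\varepsilon$, of uniformly bounded duration and speed.

Indeed, for two points of the class we take part of an iterated loop of small action and replace it by a smooth minimizer. We then move the endpoints and use compactness.

### 2.2. Negligible sets of potentials

Fix $2\le r\le\infty$. Fix also a sequence of smooth functions $W_j\ge0$ on $X$ with the following property: whenever $Z$ is compact and $U\supset Z$ is open, some $W_j$ is positive on $Z$ and supported in $U$. A *random potential* is a series
$$V+\sum_j\varepsilon_j\xi_jW_j,$$
where $V\in C^r(X)$, the $\xi_j$ are independent and uniform on $[-1,1]$, and the $\varepsilon_j>0$ decrease fast enough for absolute convergence in $C^r$.

A subset of $C^r(X)$ is *negligible* if it lies in an $F_\sigma$ set that has probability zero for every random potential. Negligible sets are meagre, because every nonempty open set has probability one for some random potential. By Fubini's theorem, a Borel set has probability zero if all its slices in the directions of a fixed finite family of the $W_j$ are Lebesgue null.

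We also need a theorem of Zajíček [19].

**(Z)** For a convex function on $\mathbb R^N$, the points where the subdifferential has dimension at least $d$ are covered by countably many Lipschitz images of $\mathbb R^{N-d}$.

The next lemma is a variant of results of Mañé and of Bernard and Contreras [4].

**Lemma 2.1.** *For $V$ outside a negligible set, every $c$ has finitely many static classes, and every rational $c$ has exactly one.*

*Proof.* Suppose that $c$ has distinct static classes $S_0,\dots,S_{b+1}$. For $1\le i\le b+1$ choose $W_{j_i}$ positive on $S_i$ and zero on the other listed classes. By (A1), the subdifferential at $0$ of $\xi\mapsto\alpha(c,V+\sum\xi_iW_{j_i})$ has interior points in $\mathbb R^{b+1}$.

For fixed indices, the potentials with this last property for some $c$ form an $F_\sigma$ set. Its slices are null, by (Z) applied in the variables $(c,\xi)$. Likewise, two static classes for a given $c$ make $\alpha$ non-differentiable in some direction $W_j$. This happens at only countably many points of each line. ∎

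## 3. Gates

Fix a nonzero class $k\in H^1(M;\mathbb Z)$.

**Definition 3.1.** A class $c$ is *locked* if $\alpha(c+sk)=\alpha(c)$ for all small $|s|$.

**Lemma 3.2.** *If $c$ is locked and has finitely many static classes, then there is a smooth map $\varphi:X\to\mathbb T$ of class $k$ that vanishes near $\mathcal A(c)$.*

*Proof.* Let $\theta=\sum k_i\theta_i$. Take $u_\pm,e_\pm$ from (A2) for the classes $c\pm\sigma k$, with $\sigma>0$ small. The map $\varphi_0=\theta+(u_+-u_-)/2\sigma$ satisfies $2\sigma\,d\varphi_0=e_--e_+$. Its variation along a loop $\gamma$ is therefore at most
$$\frac1{2\sigma}\int(e_++e_-)\,dt=\frac{A_c(\gamma)}\sigma .$$
So $\varphi_0$ is constant on each static class, and it omits a value on a neighborhood of $\mathcal A(c)$. Hence $\theta$ has a smooth real lift there. Subtract a cutoff of this lift from $\theta$. ∎

Fix such a class $c_0$ for a potential $V_0$, and such a map $\varphi$. The *gate* and its *core* are
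$$G=\varphi^{-1}\big((\tfrac18,\tfrac78)\big),\qquad K=\varphi^{-1}\big([\tfrac14,\tfrac34]\big).$$
A *passage* of a curve $\gamma$ is a component of $\gamma^{-1}(G)$ during which $\gamma$ meets $K$. Let $\ell(\gamma)$ be the integral of $1+|\dot\gamma|$ over all passages. There is $\ell_0\in(0,1]$ such that each passage contributes at least $\ell_0$, unless it is the whole curve. In particular, $\ell\ge\ell_0$ for every loop that meets $K$.

Given $c,c'$ and $\nu>0$, a *mixed action* of $\gamma$ is an integral
$$\int\big(L+V-\omega(t)(\dot\gamma,1)\big)\,dt$$
subject to two conditions. The covectors satisfy $|\omega(t)-\omega_c|\le\nu$. On every interval during which $\gamma$ avoids $K$, they are identically $\omega_c$ or identically $\omega_{c'}$.

**Proposition 3.3.** *There are $\nu,C>0$, an open ball $\mathcal U$ about $V_0$ for the uniform norm, and an open ball $B$ about $c_0$, with the following property. For $V\in\mathcal U$ and $c,c'\in B$, every mixed action of a curve $\gamma$ is at least $\nu\ell(\gamma)-C$. If $\gamma$ is a loop, it is at least $\nu\ell(\gamma)$.*

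*Proof.* Take $u,e$ from (A2) for $(V_0,c_0)$. Choose $\nu$ so that $e\ge4\nu(1+|v|)$ over $\overline G$. Let $e'$ be the integrand of the mixed action minus $du$. If $\mathcal U$ and $B$ are small, then $e'\ge2\nu(1+|v|)$ over $\overline G$.

Put $\varepsilon=\nu\ell_0/2$. We claim that, after shrinking $\mathcal U$ and $B$, every curve satisfies
$$\int e'\,dt\ge-\varepsilon\qquad\text{if }\omega(t)\equiv\omega_c,\ c\in B.\tag{1}$$
Let $N_1,\dots,N_d$ be disjoint compact neighborhoods of the static classes of $(V_0,c_0)$, satisfying (A3) with $\varepsilon/2d$. Outside them $e$ is at least a positive multiple of $1+|v|$. We may thus assume that $e'\ge0$ there, and that the curves of (A3) have $\int e'\le\varepsilon/d$.

An arc with both endpoints in $N_i$ can be closed by one of these curves. Loops have $A_c\ge0$, so the arc has $\int e'\ge-\varepsilon/d$. Now follow an arbitrary curve until it first meets some $N_i$, remove the arc up to its last visit to $N_i$, and repeat. At most $d$ arcs are removed, and $e'\ge0$ on what remains. This proves (1).

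Suppose that $\gamma$ has $P\ge1$ passages and is not contained in $G$. There are at most $2P$ complementary intervals, and (1) applies to each. Hence
$$\int e'\ge2\nu\ell(\gamma)-2P\varepsilon\ge\nu\ell(\gamma).$$
The bound $\int e'\ge\nu\ell(\gamma)$ is immediate if $\gamma\subset G$. If there is no passage we use (1), or the definition of $\alpha$ in the case of a loop. Since $u$ is bounded, the proposition follows. ∎

**Corollary 3.4.** *All classes in $B$ are locked for all $V\in\mathcal U$. Two potentials in $\mathcal U$ that agree outside $K$ have the same $\alpha(c)$, the same $\mathcal A(c)$ and the same static classes, for every $c\in B$.*

*Proof.* The class $k$ is represented by a form supported in $K$. So for loops we have $|k(\gamma)|\le C\ell(\gamma)\le C\nu^{-1}A_c(\gamma)$. Thus $\alpha(c+sk)\le\alpha(c)$ for small $|s|$, and convexity gives equality.

Loops of action less than $\nu\ell_0$ avoid $K$. Testing each of the two potentials on the loops of small action of the other shows that the two values of $\alpha(c)$ coincide. The loops of small action are then the same. ∎

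## 4. Transition forms

We keep the notation of Proposition 3.3. Let
$$\bar X=\{(x,s)\in X\times\mathbb R:\varphi(x)=s\bmod1\},\qquad \bar\varphi(x,s)=s.$$

### 4.1. Tubes and clean pairs

For $h\in[\frac13,\frac23]$, $\tau\in[0,1)$ and small $\varepsilon>0$, define the *tube*
$$Z=\{|\varphi-h|\le\varepsilon\}\cap\bigcup_{i=0}^b\{|\theta_i-\tau|\le\varepsilon\}\subset K,$$
where distances are taken in $\mathbb T$. Let $\beta$ be a smooth function on $\mathbb T$ with integral one, supported within $\varepsilon$ of $\tau$. Then $(1-\beta(\theta_i))\,d\theta_i=df_i$ for a smooth function $f_i$ on $X$. Let $\chi$ be a smooth function of $\bar\varphi$, equal to $0$ for $\bar\varphi\le h-\varepsilon$ and to $1$ for $\bar\varphi\ge h+\varepsilon$.

For $c,c'\in B$ write $\omega_{c'}-\omega_c=\sum_{i=0}^ba_i\,d\theta_i$. The *transition form* of the tube is the form on $\bar X$ given by
$$\omega=\omega_c+\sum_{i=0}^ba_i(\chi\,d\theta_i+f_i\,d\chi).$$
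It equals $\omega_c$ where $\bar\varphi\le h-\varepsilon$ and $\omega_{c'}$ where $\bar\varphi\ge h+\varepsilon$. Since $d\omega=\sum a_i\beta(\theta_i)\,d\chi\wedge d\theta_i$, it is closed outside the preimage of $Z$. Moreover $|\omega-\omega_c|\le C_Z|c-c'|$. We always take $c'$ so close to $c$ that this is at most $\min(\nu,\frac12)$. Then
$$A_\omega(\gamma)=\int(L+V)\,dt-\int_\gamma\omega$$
is a mixed action.

Choose $z\in\mathcal A(c)$ and $z'\in\mathcal A(c')$. Both points lie outside $K$. Let $\mathcal C$ be the set of curves in $\bar X$, of any duration, that go from a lift of $z$ with $\bar\varphi<\frac14$ to a lift of $z'$ with $\bar\varphi>\frac34$. A *$\delta$-minimizer* is a curve whose action is less than the infimum plus $\delta$.

The set $\mathcal C$ contains a curve of uniformly bounded duration and speed. By Proposition 3.3, the $1$-minimizers of $A_\omega$ on $\mathcal C$ therefore satisfy
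$$\ell(\gamma)\le C_0,\tag{2}$$
with $C_0$ independent of the tube. Their subarcs also have uniformly bounded action, since the complementary arcs have action bounded below. By superlinearity, these curves are equicontinuous.

**Definition 4.1.** The pair $(c,c')$ is *clean* if, for some tube $Z$, some $z,z'$ and some $\delta>0$, every $\delta$-minimizer of $A_\omega$ on $\mathcal C$ avoids $Z$.

### 4.2. Most pairs are clean

**Lemma 4.2.** *Let $a:\mathcal C\to\mathbb R$ and $v:\mathcal C\to\mathbb R^3$ be arbitrary maps. Let $E$ be the set of $\xi\in\mathbb R^3$, $|\xi|\le R$, for which $a+\xi\cdot v$ has four $\delta$-minimizers whose vectors $v$ have norm at most $R$ and span a simplex of volume at least $w$. Then $E$ has outer measure at most $C(R,w)\,\delta^{3/2}$.*

*Proof.* Let $\Delta_\xi$ be such a simplex. Adding two minimality inequalities gives
$$(v-v')\cdot(\xi-\xi')\le2\delta$$
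for vertices $v$ of $\Delta_\xi$ and $v'$ of $\Delta_{\xi'}$. By linearity this holds for all points of the two simplices. Hence $\xi-\Delta_\xi$ and $\xi'-\Delta_{\xi'}$ are disjoint when $|\xi-\xi'|^2>2\delta$. These sets lie in a ball of radius $2R$. So $E$ is covered by $CR^3/w$ balls of radius $\sqrt{2\delta}$. ∎

**Proposition 4.3.** *There are finitely many of the functions $W_j$, relabelled $W_1,\dots,W_m$ and supported in $K$, with the following property. For $V\in\mathcal U$ and $c,c'\in B$ with $\kappa=|c-c'|>0$ small enough, the set of $\xi\in\mathbb R^m$ such that $V+\sum\xi_jW_j\in\mathcal U$ and $(c,c')$ is not clean for this potential has outer measure at most $C\kappa^{3/2}$. The constants do not depend on $V,c,c'$.*

*Proof.* Let $p$ be a large integer. Take $m=p^2$ tubes $Z_j$ with parameters
$$(h,\tau)=\Big(\frac13+\frac{ip+i'}{3p^2},\ \frac{i'}p\Big),\qquad0\le i,i'<p.$$
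These points are $1/3p$-separated and have distinct heights. Take $\varepsilon$ so small that the tubes $Z_j'$ of width $2\varepsilon$ are disjoint and lie in $K$. Choose $W_j$ positive on $Z_j$ and supported in $Z_j'$.

If a curve meets two of the $Z'_j$ through the same coordinate $\theta_i$, the part between the two visits contributes at least $1/Cp$ to $\ell$. So a curve satisfying (2) meets at most $C'p$ of the $Z'_j$, where $C'$ is independent of $p$. Fix $p>3C'$.

The allowed parameters $\xi$ form a bounded open convex set. By Corollary 3.4, the points $z,z'$ and the transition forms $\omega^j$ of the tubes can be taken independent of $\xi$. Therefore
$$A_{\omega^1}(\gamma)=a(\gamma)+\xi\cdot v(\gamma),\qquad v_j(\gamma)=\int W_j(\gamma(t),t)\,dt.$$

Suppose that the pair is not clean at $\xi$. For each $j$ there is then a $\kappa$-minimizer $\gamma_j$ of $A_{\omega^j}$ that meets $Z_j$. The forms $\omega^j$ differ by $O(\kappa)$, and only over $K$. By (2), each $\gamma_j$ is a $C\kappa$-minimizer of $A_{\omega^1}$, and $v(\gamma_j)$ is bounded. By equicontinuity, $v_j(\gamma_j)\ge w_0$ for a constant $w_0>0$.

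Put $j_0=1$. For $i=1,2,3$ choose $j_i$ such that none of $\gamma_{j_0},\dots,\gamma_{j_{i-1}}$ meets $Z'_{j_i}$. In the coordinates $(j_1,j_2,j_3)$, the vectors $v(\gamma_{j_i})$ have the form
$$(0,0,0),\quad(\ge w_0,0,0),\quad(*,\ge w_0,0),\quad(*,*,\ge w_0).$$
They span a simplex of volume at least $w_0^3/6$.

For a fixed triple of indices, the set of $\xi$ admitting four such $C\kappa$-minimizers is open, because the infimum of $a+\xi\cdot v$ is finite and concave, hence continuous. By Lemma 4.2 and Fubini's theorem, its measure is $O(\kappa^{3/2})$. We conclude by summing over the triples. ∎

## 5. A shadowing lemma for locked classes

We first describe the variational problems whose minimizers will be the shadowing orbits.

**Definition 5.1.** A *schedule* is a partition of $[0,T]$, $T\in\mathbb N$, into intervals of length at least one, of the following two kinds.

- A *free interval* carries a form $\eta_c-\lambda\,dt$ with $\lambda\in\mathbb R$. Adjacent free intervals have the same class $c$.
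- A *transition interval* lies between two free intervals and has its endpoints in $\tau+\mathbb Z$. It carries a map $\varphi:X\to\mathbb T$ whose class is a nonzero multiple of $k$, a closed set $Z\supset\{t=\tau,\ |\varphi-h|\le\varepsilon\}$, and a form $\omega$ on $\bar X$ that is closed outside the preimage of $Z$. This form equals that of the preceding interval where $\bar\varphi\le h-\varepsilon$, and that of the following interval where $\bar\varphi\ge h+\varepsilon$. One of these two inequalities is imposed as a *constraint* at certain times in $\tau+\mathbb Z$. The first is imposed at the left endpoint and the second at the right endpoint.

An *admissible curve* is a curve on $[0,T]$, together with a lift satisfying the constraints on each transition interval. Its action is $\int(L+V)\,dt$ minus the integrals of the forms. It is *unobstructed* if it avoids $Z$ on each transition interval. Its constraints are then strict.

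A *scheme* from $c$ to $c'$ is a finite set of schedules with first class $c$ and last class $c'$. Its minimizers are taken over all its schedules and all admissible curves with given endpoints in $M$. The scheme is *effective* if all its minimizers are unobstructed. It is *effective from* a finite set $F\subset M$ if the same holds, for every final point, when we also minimize over initial points in $F$.

**Lemma 5.2.**

1. *Minimizers exist, and unobstructed minimizers are solutions of $L+V$.*
2. *A scheme that is effective (from $F$), followed by an effective scheme starting at its last class, is effective (from $F$).*
3. *The set of $V$ for which a given scheme is effective is open for the uniform norm.*

*Proof.* Existence is Tonelli's theorem. The lifts cause no loss of compactness, since they cross the level $\bar\varphi=h$. A small variation of an unobstructed curve is admissible. It does not change the total integral of the forms, which are closed near the curve and have equal spatial parts at the junctions. So an unobstructed minimizer is a local minimizer of $\int(L+V)\,dt$. This proves the first assertion.

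For the second, each part of a minimizer is a minimizer of its own problem.

For the third, let $V_i\to V$ have obstructed minimizers. Their actions are bounded, so a subsequence converges uniformly to an obstructed admissible curve. The action is lower semicontinuous, and the endpoints of any competitor can be adjusted at small cost on the first and last free intervals. So the limit is a minimizer for $V$. ∎

**Lemma 5.3.** *In the setting of Section 4, let $(c,c')$ be clean, and suppose that $c$ and $c'$ each have one static class. Then there is an effective scheme from $c$ to $c'$ whose forms are $\omega_c$, $\omega$ and $\omega_{c'}$.*

*Proof.* Let $A_*=\inf_{\mathcal C}A_\omega$. Choose $\delta>0$ such that $7\delta<\nu\ell_0$ and every $8\delta$-minimizer avoids $Z$. Fix a $\delta$-minimizer $\gamma_*\in\mathcal C$, defined on a subinterval of $(\tau-T_0,\tau+T_0)$ with $T_0\in\mathbb N$.

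By (A3), there is a neighborhood $N$ of $\mathcal A(c)$ such that every $x\in N$ is joined to $z$ by curves $[z,x]$ and $[x,z]$ of bounded duration, which form a loop of action at most $\delta$. Such loops avoid $K$. Define $N'$ likewise for $c'$ and $z'$.

Take integers $T_0\ll T_1\ll T_2\ll T_3$. Up to a shift of time, our schedules are defined on $[-T,T']$, where $T,T'$ run over the integers in $[T_2,T_3]$. The transition interval is $[\tau-T_1,\tau+T_1]$. The constraints are
$$\bar\varphi\le h-\varepsilon\ \text{ at time }\tau-i,\qquad\bar\varphi\ge h+\varepsilon\ \text{ at time }\tau+i,\qquad T_0\le i\le T_1.$$

Extend $\gamma_*$ at each end by a loop of duration at least $2T_2$ and action at most $\delta$. Call the result $\gamma_{**}$. It satisfies the constraints and has action at most $A_*+3\delta$. If $T_3$ is large, adding arcs of bounded duration at its ends gives admissible curves.

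Let $\gamma$ be a minimizer of the scheme. Comparison with $\gamma_{**}$ bounds its action independently of $T_1,T_2,T_3$. This action is a mixed action. By Proposition 3.3, the number of passages, their total duration, and the actions of all subarcs are bounded in the same way.

Consequently, for large $T_1$ and $T_2$, there are times $t_1<t_2<t_3<t_4$ at which the points $x_i=(\gamma(t_i),t_i)$ have the following properties.

- We have $x_1\in N$ and $x_4\in N'$. The times $t_1,t_4$ lie in the free intervals, at a bounded distance from the two ends.
- We have $x_2\in N$ with $\bar\varphi<\frac14$, and $x_3\in N'$ with $\bar\varphi>\frac34$. The times $t_2,t_3$ lie in the transition interval.

To find $t_2$, take a long subinterval of $[\tau-T_1,\tau-T_0]$ on which $\gamma$ avoids $K$. The constraints force $\bar\varphi<\frac14$ there. So the form is $\omega_c$, and (A2) applies. The other times are found in the same way.

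Let $I_1,I_2,I_3$ be the mixed actions of
$$[z,x_1]*\gamma|_{[t_1,t_2]}*[x_2,z],\qquad[z,x_2]*\gamma|_{[t_2,t_3]}*[x_3,z'],\qquad[z',x_3]*\gamma|_{[t_3,t_4]}*[x_4,z'].$$
The first and third curves are loops, and the second belongs to $\mathcal C$. So $I_1,I_3\ge0$ and $I_2\ge A_*$. Replacing $\gamma|_{[t_1,t_4]}$ by $[x_1,z]*\gamma_{**}*[z',x_4]$ gives an admissible competitor. Minimality yields
$$I_1+I_2+I_3\le A_*+7\delta.$$
The two loops therefore avoid $K$, and the middle curve avoids $Z$. Thus $\gamma$ is unobstructed. ∎

We say that a scheme *lies over* a set $\Omega$ of classes if each of its forms is within distance $1$ of some $\eta_c-\lambda\,dt$ with $c\in\Omega$.

**Theorem 5.4** (Shadowing lemma). *Outside a negligible set, every potential has the following properties. Each rational class has one static class. The set of locked classes is open. For every connected open set $\Omega$ of locked classes:*

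1. *any two rational classes in $\Omega$ are joined by an effective scheme lying over $\Omega$;*
2. *for any sequence $c_i\in\overline\Omega$, $i\ge0$, and any neighborhoods of the sets $\tilde{\mathcal A}(c_i)$, some orbit visits these neighborhoods in order.*

Potentials with these properties will be called *regular*. Adding a constant does not affect regularity.

*Proof.* Consider the pairs $(V_0,c_0)$ for which $c_0$ is locked and has finitely many static classes. They are covered by countably many sets $\mathcal U\times B$ from Proposition 3.3. We take each $B$ so small that its forms $\eta_c$ differ by at most $\frac12$.

Fix one such set, and distinct rational $c,c'\in B$. Let $O$ be the open set of potentials that have an effective scheme from $c$ to $c'$ lying over $\{c\}$. We show that $\mathcal U\setminus O$ is negligible.

Take a slice of $\mathcal U$ in the directions $W_1,\dots,W_m$ of Proposition 4.3. Suppose that it contains a potential satisfying the conclusion of Lemma 2.1. By Corollary 3.4, the rational classes in $B$ have one static class throughout the slice. Divide the segment $[c,c']$ into $N$ equal steps. All the steps are clean outside a subset of the slice of outer measure at most
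$$N\cdot CN^{-3/2}.$$
When they are all clean, the potential lies in $O$, by Lemmas 5.3 and 5.2. Letting $N\to\infty$, we see that the slice meets $\mathcal U\setminus O$ in a null set. All other slices lie in the negligible set of Lemma 2.1. So $\mathcal U\setminus O$ is negligible.

Discard these countably many sets and the set of Lemma 2.1. The locked set is then open by Corollary 3.4. The first assertion follows by covering a path in $\Omega$ with balls $B$ and concatenating.

For the second assertion, shrink the neighborhoods to compact ones. The function $e$ of the class $c_i$ is at least a positive multiple of $1+|v|$ outside the $i$-th neighborhood. Hence, if $c_i'\in\Omega$ is rational and close to $c_i$, every sufficiently long minimizer of $A_{c_i'}$ enters that neighborhood. Concatenate long free intervals of classes $c_i'$ with effective schemes from $c_i'$ to $c'_{i+1}$. Minimizers of the finite concatenations are solutions with bounded initial speed, and each visit occurs before a time independent of the total length. A limit of these solutions is the required orbit. ∎

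## 6. Escape in quasi-periodic media

**Theorem 6.1.** *Let $n\ge2$, $2\le r\le\infty$, and let $L$ be a Tonelli Lagrangian on $\mathbb T^n$. There is a residual set of pairs $(\varpi,V)\in\mathbb R\times C^r(\mathbb T^n\times\mathbb T\times\mathbb T)$ with the following property. For some $y\in\mathbb T$, the Lagrangian*
$$L(q,\dot q,t)+V(q,t,y+\varpi q_n),\qquad q\in\mathbb R^n,$$
*has a solution with $|\dot q(t)|\to\infty$ as $t\to+\infty$.*

### 6.1. Flats

Let $M=N\times(\mathbb R/Q\mathbb Z)$, with coordinates $(x,\psi)$, and let $k=[d\psi/Q]$. Write classes as $c=(J,P)$, so that $\eta_c=\eta_J+P\,d\psi$. A loop is *null* if $\Delta\psi:=\int d\psi$ vanishes. Let $E(J)$ be the least number for which
$$A(\gamma)=\int(L+V+E(J))\,dt-\int_\gamma\eta_J$$
is nonnegative on null loops. Taking the supremum and the infimum over loops, put
$$P_-=\sup_{\Delta\psi<0}\frac{A}{\Delta\psi},\qquad P_+=\inf_{\Delta\psi>0}\frac{A}{\Delta\psi}.$$
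High iterates of two loops with windings of opposite signs can be joined into a null loop at bounded cost. Hence $P_-\le P_+$.

By definition, $\alpha(J,P)\ge E(J)$, with equality exactly on $[P_-,P_+]$. We call this interval the *flat* of $J$. The locked classes are given by the interior points of the flats.

For a regular potential the locked set is open and its fibres are intervals. So, if all flats over a connected open set of $J$'s have positive length, the locked classes over that set form a connected open set.

### 6.2. Slow modulation

Now let $q=(x,\psi)\in\mathbb T^{n-1}\times\mathbb R$, and put
$$V_{\varpi,y}(q,t)=V(q,t,y+\varpi\psi).$$
If $\varpi$ is rational with reduced denominator $Q$, this is a potential on $M_Q=\mathbb T^{n-1}\times(\mathbb R/Q\mathbb Z)$. We call it the *slice* of phase $y$, and write $\alpha(c;y)$ and $E(J;y)$ for its critical values.

Phases that differ by a multiple of $1/Q$ give slices that differ by an integer translation of $\psi$. Thus these functions have period $1/Q$ in $y$. They differ from the critical values of $L$ by at most $\sup|V|$, so flats are bounded uniformly in $\varpi$. Since $E(J;y)$ is a supremum of averages over null loops, it is convex in $J$ and semiconvex in $y$.

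Fix a rational $\varpi_0$ with denominator $Q$, a potential $V_0$, and $J_0$. Suppose that the corresponding function $s\mapsto E_0(J_0;s)$ attains its maximum $E_*$ on a set $S$ that is finite modulo $1/Q$. Fix a bounded $1/Q$-periodic function $P(s)$, continuous off $S$, such that
$$\alpha_0((J_0,P(s));s)<E_*\qquad(s\notin S).\tag{3}$$
Such a function exists: choose points of the flats, and use convexity and a partition of unity.

For a rational $\varpi=\varpi_0+\delta$ with $\delta\ne0$, and a phase $y$, call $s=y+\delta\psi$ the *local phase*. For curves in $\mathbb T^{n-1}\times\mathbb R$ put
$$\hat A(\gamma)=\int\big(L+V_{\varpi,y}+E(J;y)\big)\,dt-\int_\gamma\big(J\cdot dx+P(s)\,d\psi\big),$$
where $E$ refers to $(\varpi,V)$.

**Lemma 6.2.** *The following hold for all $y$ when $(\varpi,V,J)$ is close enough to $(\varpi_0,V_0,J_0)$. The required closeness may depend on $\rho$ and $d$.*

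1. *Every curve satisfies $\hat A\ge-C(1+|\Delta\psi|)$.*
2. *For each $\rho>0$ there is $\lambda>0$ such that $\hat A\ge\lambda|\Delta\psi|$ whenever $|\Delta s|\ge\rho$.*
3. *Suppose that $J=J_0$ and that $P$ is constant. For each $d>0$ there are $l,g>0$ such that $\hat A\ge g$ for every null loop whose local phase stays within $l$ of a point at distance at least $d$ from $S$.*

*In particular, the flat of $J$ contains a fixed interval centred at the mean value of $P$.*

*Proof.* For the first assertion, close the curve to a null loop by a curve of bounded speed and duration at most $2+|\Delta\psi|$.

Next take a null loop that almost attains $E_*=E_0(J_0;s_0)$, with $s_0\in S$. Translate it by a multiple of $Q$ to a place where the local phase is $s_0+O(\delta)$. This shows that
$$E(J;y)\ge E_*-o(1).\tag{4}$$

Fix $d>0$. By (3), there is $g>0$ such that $\alpha_0((J_0,P(s_1));s_1)\le E_*-3g$ whenever $\operatorname{dist}(s_1,S)\ge d$. For such $s_1$ consider the frozen action
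$$A^0(\gamma)=\int\big(L+(V_0)_{\varpi_0,s_1}+E_*-2g\big)\,dt-\int_\gamma\big(J_0\cdot dx+P(s_1)\,d\psi\big).$$
If $\gamma$ has duration $T$, closing it in $M_Q$ gives $A^0\ge gT-C$. For null loops we have $A^0\ge gT$. Superlinearity gives $A^0\ge\operatorname{length}(\gamma)-CT$. Combining these, we find $\mu=\mu(d)>0$ such that
$$A^0\ge2\mu\operatorname{length}(\gamma)-C.$$

Suppose that the local phase stays within a small distance $l=l(d)$ of $s_1$. By (4),
$$\hat A\ge A^0-\mu\operatorname{length}(\gamma).$$
The last term can be omitted if $J=J_0$ and $P$ is constant, which proves the third assertion.

Now take two levels of $\psi$ whose local phases are within $l$ of $s_1$. A curve from one level to the other consists of an arc that stays between them and two arcs with $\Delta\psi=0$. Using the first assertion for those two arcs, we get
$$\hat A\ge\mu(d)\,|\Delta\psi|-C(d).\tag{5}$$

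For the second assertion, we may cut the curve and assume that $\rho\le|\Delta s|\le2\rho$. Choose $d_0$ so that the $d_0$-neighborhood of $S$ occupies length at most $\rho/2$ in any interval of length $2\rho$. Choose $d_1<d_0$ so that the $d_1$-neighborhood occupies length at most $\mu(d_0)\rho/4C$, with $C$ from the first assertion.

Cut the curve at its first visits to finitely many levels, whose number is bounded independently of $\delta$. Apply (5) with $d_0$ outside the larger neighborhood, (5) with $d_1$ between the two, and the first assertion inside the smaller one. This gives
$$|\delta|\,\hat A\ge\tfrac12\mu(d_0)\rho-\tfrac14\mu(d_0)\rho-O(|\delta|),$$
which proves the second assertion.

Finally, let $Q'$ be the denominator of $\varpi$. Along a non-null loop in $M_{Q'}$, the increment $\Delta s$ is a nonzero multiple of $1/Q$. So $P(s)$ may be replaced by its mean in $\hat A$. The last statement follows from the second assertion with $\rho=1/Q$. ∎

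### 6.3. Passing to the next scale

**Definition 6.3.** A *state* consists of a rational $\varpi_0$ with denominator $Q$, a potential $V_0$, a phase $y_0$, a rational class $c=(J,P)$, a scheme $\Sigma$ on $M_Q$ with last class $c$, and a finite set $F\subset M_Q$, such that:

- $P$ lies in the flat of $J$ for every phase;
- $E_0(J;\cdot)$ attains its maximum only on $S=y_0+\frac1Q\mathbb Z$;
- $\Sigma$ is effective from $F$ for the slice of phase $y_0$.

**Proposition 6.4.** *For every state there is a neighborhood $\mathcal O$ of $(\varpi_0,V_0)$ with the following property. Let $(\varpi,V)\in\mathcal O$, where $\varpi\ne\varpi_0$ is rational with denominator $Q'$ divisible by $Q$, and let the slice $V_{\varpi,y}$ be regular.*

*Then $c$ is locked for this slice. After changing $y$ by a multiple of $1/Q'$, the lift of $\Sigma$ to $M_{Q'}$, followed by a long free interval of class $c$, is effective from some finite set $F'$.*

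*If all the old minimizers satisfy $|\gamma(1)-\gamma(0)|<R_0$ in $\mathbb R^n$, then $\mathcal O$ can be chosen so that the new ones do too.*

*Proof.* Lemma 6.2 applies with the constant function $P$. So $c$ is locked and $\hat A=A_c$. It suffices to take a sequence of such data with $(\varpi,V)\to(\varpi_0,V_0)$ and to prove the conclusion for its late terms. The symbol $o(\cdot)$ refers to this sequence.

*Step 1. Location of the Aubry set.* By Lemma 6.2(2), loops of small action are null, and the local phase varies along them by $o(1)$. By Lemma 6.2(3), it stays within $o(1)$ of $S$. There is only one static class, so any two points of $\mathcal A(c)$ lie on a common loop of this kind.

An integer translation of $\psi$ changes $y$ by a multiple of $1/Q'$. It changes the local phases by any desired multiple of $1/Q$ modulo one. We may therefore assume that each point of $\mathcal A(c)$ has a lift with local phase $y_0+o(1)$. Let $F'$ be the image in $M_{Q'}$ of the lifts of $F$ with $|s-y_0|\le1/4Q$.

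*Step 2. Location of the junction.* Give the added free interval the form $\omega_c$. Let $\gamma$ be a minimizer from $F'$, lifted so that it starts where $|s-y_0|\le1/4Q$. Let $t_0$ be the time at which its $\Sigma$-part ends.

If the free interval is long enough, (A2) gives a time $t_1\ge t_0+1$ and an orbit $\gamma_*$ of $\tilde{\mathcal A}(c)$ with the following property. At a cost of at most $1$, we can deform $\gamma_*$ on $[t_1-1,t_1]$ so that it ends at $\gamma(t_1)$ in $M_{Q'}$.

We compare $\gamma|_{[0,t_1]}$ with a curve that goes from $F'$ to $\gamma_*(t_0)$ and then follows the deformed $\gamma_*$. By Step 1, the first part can be chosen admissible and of bounded action. The orbit $\gamma_*$ minimizes among all curves with its endpoints, and these endpoints are at distance $o(1/|\delta|)$. So its action is at most $o(1/|\delta|)$. The same upper bound therefore holds for the action of $\gamma|_{[0,t_1]}$.

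The action of the $\Sigma$-part is at least its length minus a constant. By Lemma 6.2(1) and (2), the action of $\gamma|_{[t_0,t_1]}$ is at least $-o(1/|\delta|)$. So both actions are $o(1/|\delta|)$, and the increment of the local phase is $o(1)$ on both parts.

At time $t_1$ the local phase is within $o(1)$ of $S$. At time $0$ it is within $1/4Q$ of $y_0$. Hence it equals $y_0+o(1)$ at time $t_0$.

*Step 3. Passage to the limit.* The $\Sigma$-part minimizes among admissible curves from $F'$ to $\gamma(t_0)$. So its action and its length are bounded. Translate it by a multiple of $Q$ so that $\gamma(t_0)$ stays in a fixed compact set.

By Step 2, the translated potentials converge locally uniformly to $(V_0)_{\varpi_0,y_0}$. The translated sets of initial points eventually contain any given lift of $F$. As in Lemma 5.2(3), every limit of the $\Sigma$-parts projects to a minimizer of $\Sigma$ from $F$. Such minimizers are unobstructed and satisfy the strict bound $R_0$. Both properties are open for uniform convergence, so they hold for the late terms. ∎

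### 6.4. Proof of Theorem 6.1

We use the Banach–Mazur game in the complete metric space $\mathbb R\times C^r$. Two players alternately choose nested nonempty open sets. A set is residual if the second player can force the intersection to lie in it [18]. The first two steps prepare a move, the third describes the strategy, and the fourth produces the orbit.

Put $J_j=(j,0,\dots,0)\in\mathbb R^{n-1}$. Let $D_j$ be the open $1$-neighborhood of the segment $[J_{j-1},J_j]$. Suppose that the opponent has chosen an open set $\mathcal V$ at move $j\ge0$. All perturbations below are so small that we remain in $\mathcal V$.

*Step 1. Opening the flats.* Choose $(\varpi',V')\in\mathcal V$ with $\varpi'$ rational, of denominator $Q'$. For a function $g$ on $\mathbb T$, the expression $g(Q'(y-\varpi'q_n))$ is well defined for $(q,y)\in\mathbb T^n\times\mathbb T$. Adding it to $V'$ subtracts $g(Q's)$ from $E(J;s)$.

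Let $g$ range over the $2n$-dimensional space of trigonometric polynomials of degree at most $n$ and mean zero. The function
$$(J,g)\mapsto\max_s\big(E(J;s)-g(Q's)\big)$$
is convex on $\mathbb R^{n-1}\times\mathbb R^{2n}$. Where there are $n+1$ maximizers modulo $1/Q'$, its subdifferential has dimension at least $n$. By (Z), for almost every $g$ this happens for no $J$. So we may assume that $E(J;\cdot)$ has finitely many maximizers modulo $1/Q'$, for every $J$.

Apply Lemma 6.2 at each point of $\overline{D_j}$ and use compactness. We obtain a rational number $P_j$ and a neighborhood of $(\varpi',V')$ with the following property. For every $(\varpi,V)$ in this neighborhood with $\varpi\ne\varpi'$ rational, and for every phase, all flats over $D_j$ have positive length and $c_j=(J_j,P_j)$ is locked.

Fix such a frequency $\varpi_j$, with denominator $Q_j$. If $j\ge1$, we also require $\varpi_j\ne\varpi_{j-1}$ and $Q_{j-1}\mid Q_j$. Such rationals are dense.

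*Step 2. Choosing the phase.* We need a phase whose slice is regular and which also maximizes $f(s)=E(J_j;s)$, now computed for $\varpi_j$.

Take an interval $I$ of length less than $1/2Q_j$ around a maximizer of $f$. By adding a small function of the phase, we arrange that all maximizers lie in the interior of $I$, modulo $1/Q_j$. This persists under small perturbations.

For $s$ near $I$, the map $(q,t,s)\mapsto(q,t,s+\varpi_jq_n)$, with $q\in M_{Q_j}$, is a diffeomorphism onto an open subset of $\mathbb T^n\times\mathbb T\times\mathbb T$. So we can add the same small random series $\sum\varepsilon_i\xi_iW_i$ to all slices with $s\in I$, and cut it off in $s$. By Theorem 5.4 and Fubini's theorem, for some realization the slice is regular for almost every $s\in I$. Fix this realization.

Now add a small function of the phase that equals $\lambda s$ on $I$. Suppose that $s$ maximizes $f(s)-\lambda s$ and that $s'$ maximizes $f(s)-\lambda's$, both in the interior of $I$. Since $f$ is semiconvex, it is differentiable at these points, with derivatives $\lambda$ and $\lambda'$. Semiconvexity and maximality give
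$$-C|s-s'|^2\le(\lambda-\lambda')(s-s')\le0.$$
Thus $|\lambda-\lambda'|\le C|s-s'|$. The null set of irregular phases therefore accounts for only a null set of $\lambda$.

Choose $\lambda$ outside this set, and let $y_j$ be a maximizer. Finally add a small nonnegative function of the phase that vanishes only at $y_j$ modulo $1/Q_j$. Call the resulting potential $V_j$. Its slice of phase $y_j$ is regular, and the first two conditions of Definition 6.3 hold for $c_j$.

*Step 3. The strategy.* If $j=0$, let $\Sigma_0$ be one free interval of class $c_0$, and let $F_0$ be a point. Choose $R_0$ so that its minimizers satisfy $|\gamma(1)-\gamma(0)|<R_0$.

If $j\ge1$, our previous move ensures that Proposition 6.4 applies to the previous state and to $(\varpi_j,V_j)$. It extends the lift of $\Sigma_{j-1}$ to a scheme that ends at $c_{j-1}$ and is effective from a set $F_j$.

The classes $c_{j-1}$ and $c_j$ are rational and locked. By Step 1 and Section 6.1, the locked classes over $D_j$ form a connected open set. So Theorem 5.4 joins $c_{j-1}$ to $c_j$ by an effective scheme lying over this set. Appending it gives a scheme $\Sigma_j$ and a new state.

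In both cases we answer with a ball about $(\varpi_j,V_j)$ of radius less than $2^{-j}$. We take its closure inside $\mathcal V$ and inside the neighborhood that Proposition 6.4 assigns to the new state.

*Step 4. The escaping orbit.* The pairs $(\varpi_j,V_j)$ converge to the unique point $(\varpi,V)$ of the intersection. Let $\gamma_j$ be a minimizer of $\Sigma_j$ from $F_j$. It is a solution for $(\varpi_j,V_j)$ with phase $y_j$, and its duration tends to infinity with $j$.

On $[0,1]$ the curve $\gamma_j$ minimizes the action between points at distance less than $R_0$. So its initial speed is bounded independently of $j$. After integer translations and passage to a subsequence, the phases and the initial conditions converge. The curves $\gamma_j$ then converge, in $C^1$ on bounded intervals, to a solution $\gamma:[0,\infty)\to\mathbb R^n$ for $(\varpi,V)$.

Let $T_i$ be the largest duration of a schedule of $\Sigma_i$. After time $T_i$, every form in the schedule of $\gamma_j$ is within distance $1$ of a constant form whose $dq_1$-coefficient is at least $i-1$.

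Take a unit interval $[t_0,t_0+1]$ after $T_i$ whose interior contains no junction and no constraint time. On it, replace $\gamma_j(t)$ by
$$\gamma_j(t)+(t-t_0)(1,0,\dots,0).$$
Since $n\ge2$, this preserves the endpoints in $M_{Q_j}$ and the endpoints of the lifts. So the new curve is admissible. If the speed of $\gamma_j$ is at most $R$ on the interval, the action changes by at most $C(R)-i$, with $C(R)$ independent of $i$ and $j$. By minimality, $i\le C(R)$.

Junctions and constraint times are at least one unit apart, so such intervals cover the part of the domain of $\gamma_j$ after $T_i+1$. Also, the speed at one time bounds the speed on the whole interval. Hence there are numbers $R_i\to\infty$ such that $|\dot\gamma_j(t)|\ge R_i$ for all $t\ge T_i+1$ in the domain of $\gamma_j$. The same inequalities hold for $\gamma$, and so $|\dot\gamma(t)|\to\infty$. ∎

## Appendix

### An arbitrary system coupled to a heavy rotator

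Here the potential is periodic, and the slow variable is a mechanical degree of freedom. Let $L$ be any Tonelli Lagrangian on a closed connected manifold $N$ with first Betti number $b\ge1$. On $N\times\mathbb T$ consider
$$L_m=L(x,\dot x,t)+\tfrac m2\dot\psi^2+V(x,\psi,t).$$
The coupling $V$ is not assumed to be small. We use the notation of Section 6.1.

**Theorem A.** *For $V\in C^r(N\times\mathbb T\times\mathbb T)$ outside a negligible set, and for every $R>0$, there is $m_0$ such that the following holds for all integers $m\ge m_0$. Given classes $(J_i,P_i)$, $i\ge0$, with $|J_i|<R$ and $P_i$ in the flat of $J_i$, some orbit of $L_m$ visits in order any prescribed neighborhoods of the Aubry sets $\tilde{\mathcal A}(J_i,P_i)$.*

*Proof.* (1) Outside a negligible set, $V$ is regular for every integer $m\ge1$. By Theorem 5.4 and Section 6.1, it suffices to show that all flats over $|J|\le R$ have positive length when $m$ is large.

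(2) Let $\alpha^\psi(J)$ be the $\alpha$-function of $L+V(\cdot,\psi,\cdot)$ on $N$. We claim that, outside a negligible set, $\psi\mapsto\alpha^\psi(J)$ is nonconstant for every $J$.

Take distinct levels $\psi_0,\dots,\psi_{b+1}$. For $1\le i\le b+1$ choose $W_{j_i}$ positive on the level $\psi_i$ and zero on the others. For the potential $V+\sum\xi_iW_{j_i}$, the equations $\alpha^{\psi_i}(J)=\alpha^{\psi_0}(J)$ determine $\xi\in\mathbb R^{b+1}$ as a locally Lipschitz function of $J\in\mathbb R^b$. So the exceptional set, which is an $F_\sigma$, has null slices.

(3) Loops with constant $\psi$ show that $E(J)\ge\max_\psi\alpha^\psi(J)$. By (2) and compactness, there are $g>0$ and $l\in(0,1)$, independent of $m$, with the following property. For each $|J|\le R$ there is an interval $I=[\psi_1,\psi_1+l]$ such that
$$E(J)\ge\alpha^{\psi_1}(J)+2g,\qquad|V(\cdot,\psi,\cdot)-V(\cdot,\psi_1,\cdot)|\le g\quad(\psi\in I).$$
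A null loop that stays in $I$ and touches both its ends has action at least
$$\int\big(\tfrac m2\dot\psi^2+g\big)\,dt\ge2l\sqrt{2mg}.$$

(4) The number $E(J)$ is bounded independently of $m$. So any two points on the same level of $\psi$ are joined within that level by a curve of action at most $D$, with $D$ independent of $m$. It follows that every arc with $\Delta\psi=0$ has action at least $-D$.

(5) Suppose that $P_-=P_+=P$, and use the action $A_{(J,P)}$. There are loops of both winding signs with arbitrarily small action per turn. Cutting their lifts at the levels $\psi_1+\mathbb Z$, we find an arc from $\psi_1$ to $\psi_1+1$ and an arc back, each of action at most $1$. Join them into a null loop of action at most $2+2D$.

Keep one upward and one downward crossing of $I$, each lying within $I$. Replace the two remaining arcs by connections within the two boundary levels. By (4), the resulting loop has action at most $2+6D$. For large $m$ this contradicts (3). ∎
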